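# Spectral Gap, Edge Expansion and Mixing Time of Transitive Nonnegative Matrices

Claude

*Autonomous unpublished manuscript*

## Abstract

We study what the eigenvalues of a nonreversible Markov chain determine about its expansion and mixing. For general chains on $n$ states, Mehta and Schulman showed that the Cheeger–Buser inequality loses a power of $n$. We have three main results.

1. The loss is only polylogarithmic when the chain has a transitive group of symmetries. For the random walk on any strongly connected vertex-transitive digraph of out-degree $k$, the edge expansion $\phi$ and the spectral gap $\Delta$ satisfy
$$\frac{\min\{\Delta,1/k\}}{(\log 4n)^{C}}\le\phi\le\sqrt{2\Delta}.$$
The mixing time is at most $(\log 4n)^C(1/\gamma+k)$, where $\gamma$ is the absolute spectral gap. For arc-transitive digraphs the terms in $k$ disappear. No normality is assumed.

2. The proof rests on a metric form of Jordan's theorem on derangements. Every transitive group of isometries of an $n$-point metric space contains an element that moves *every* point by at least a $(\log 4n)^{-C}$ fraction of the diameter.

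3. A power of $\log n$ must be lost. There are arc-transitive digraphs with $\Delta\ge1/2$ and $\phi=O(1/\sqrt{\log n})$.

## 1 Introduction

### 1.1 Eigenvalues without reversibility

Let $A$ be an irreducible doubly stochastic matrix on a set $X$ of $n\ge2$ states. Its *spectral gap* and *absolute spectral gap* are
$$\Delta=1-\max\operatorname{Re}\lambda,\qquad \gamma=1-\max|\lambda|,$$
where $\lambda$ runs over the eigenvalues other than 1. Its *edge expansion* and *mixing time* are
$$\phi=\min_{0<|S|\le n/2}\frac1{|S|}\sum_{x\in S,\,y\notin S}A(x,y),\qquad \tau_\epsilon=\min\Big\{t:\ \max_x\sum_y\big|A^t(x,y)-\tfrac1n\big|\le\epsilon\Big\}.$$

For symmetric $A$, the Cheeger–Buser inequalities give $\Delta/2\le\phi\le\sqrt{2\Delta}$, and the mixing time is $1/\gamma$ up to a factor of order $\log n$. The upper bound on $\phi$ holds without symmetry [Fie95]. The lower bound does not. Mehta's thesis [Meh22], building on his work with Schulman [MS20], proves $\phi\ge\Delta/(15n)$ and constructs matrices with $\phi\le\Delta/\sqrt n$. General bounds on the mixing time in terms of eigenvalues also lose a factor of $n$ [Jer13, Meh22].

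The chains used in algorithms have exponentially many states. A polylogarithmic loss would therefore leave the eigenvalues useful, while a power of $n$ does not. This is the reason given in [MS20] for asking how large the loss is.

The constructions in [Meh22] have special states, such as a vertex that holds the walk or the two ends of a long path. Card shuffles and walks on groups have none.

> **Question 1.** If all states of a nonreversible chain look alike, do its eigenvalues control its expansion and mixing up to a polylogarithmic factor?

### 1.2 The Cheeger–Buser inequalities for transitive chains

Call $A$ *transitive* if some transitive group $G\le\operatorname{Sym}(X)$ satisfies $A(gx,gy)=A(x,y)$ for all $g\in G$ and $x,y\in X$. Every irreducible nonnegative matrix with such a group is a scalar multiple of a transitive chain.

An *arc* is a pair $(x,y)$ with $x\ne y$ and $A(x,y)>0$. The *weight* of a $G$-orbit of arcs is the probability that one step of the chain uses an arc of that orbit. It does not depend on the starting state. Let $\beta$ be the least such weight. For the simple random walk on a digraph of out-degree $k$ we have $\beta\ge1/k$. If the digraph is arc-transitive and has no loops, then $\beta=1$.

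Throughout, $L=2+\log_2n$.

**Theorem 1.1.** *There is an absolute constant $C$ such that every irreducible transitive chain satisfies the following.*

1. *The edge expansion satisfies*
$$L^{-C}\min\{\Delta,\beta\}\le\phi\le\sqrt{2\Delta}.$$
2. *If $\gamma>0$ and $0<\epsilon<1$, then*
$$\Big(\frac1\gamma-1\Big)\ln\frac1\epsilon\ \le\ \tau_\epsilon\ \le\ L^C\Big(\frac1\gamma+\frac1\beta\Big)\ln\frac2\epsilon .$$
3. *The digraph of arcs has directed diameter at most $L^C/\Delta$. Every set $S$ with $|S|\le n/2$ has at least $L^{-C}\Delta|S|$ out-neighbours outside $S$.*

The new statements are the lower bound in (1), the upper bound in (2), and (3). They answer Question 1 for all vertex-transitive digraphs of polylogarithmic degree, which includes such Cayley digraphs of every finite group. They also answer it for all arc-transitive digraphs of any degree. Part (3) holds for all weights.

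We compare this with what was known. Representation theory splits a transitive $A$ into blocks of size at most $\sqrt n$. Applying the Schur-form argument of [Meh22] block by block then loses a factor of order $\sqrt n$. Blocks of polynomial size do occur, for instance for $\mathrm{PSL}_2(p)$. Lubetzky, Lubotzky and Parzanchevski [LLP17] and Parzanchevski [Par18] obtain strong mixing bounds for *almost-normal* digraphs, whose blocks have bounded size. For nilpotent groups, Hermon, Huang and Salez [HHS26] compare relaxation times of nonreversible walks in their work on cutoff. Other approaches replace the eigenvalues of $A$ by singular values [Fil91, Cha23]. We know of no earlier polylogarithmic bound that applies to all groups.

We have not been able to remove $\beta$ from (1) and (2) in general. We can remove it for card shuffling.

**Theorem 1.2.** *Every irreducible random walk on $\operatorname{Sym}(N)$, $N\ge6$, with any step distribution, has $\phi=\Omega(\Delta/N^9)$. If $\gamma>0$, it also has $\tau_\epsilon=O(N^{10}\gamma^{-1}\ln(2/\epsilon))$.*

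### 1.3 A quantitative version of Jordan's theorem

Jordan's theorem says that a transitive group on $n\ge2$ points has an element without fixed points. We need to know how far such an element can move the points.

**Theorem 1.3.** *There is an absolute constant $C_0$ with the following property. Let $G$ act transitively on $n\ge2$ points and preserve a pseudometric $d$. If every $g\in G$ moves some point by at most $R$, then $\operatorname{diam}(d)\le L^{C_0}R$.*

The case $R=0$ is Jordan's theorem. For graphs, the theorem bounds from below what Potočnik, Šajna and Verret [PSV07] call the absolute mobility.

Jordan's theorem also says that a set meeting every conjugacy class generates the group, which is the starting point of invariable generation [KLS11]. Theorem 1.3 shows that such a set generates with polylogarithmic diameter. For arbitrary generating sets this fails in cyclic groups, and for nonabelian simple groups it is Babai's conjecture. Eberhard, Maini, Sabatini and Tracey [EMST26] bound the diameter of a group in terms of its simple factors and the exponents of its abelian sections. Our hypothesis removes the dependence on both.

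The proof uses the classification of finite simple groups, and we do not compute $C_0$.

### 1.4 A construction

The de Bruijn digraphs lose a factor of $\log n$, but they are not vertex-transitive.

> **Question 2.** Is any loss necessary in Theorem 1.1(1)?

**Theorem 1.4.** *For infinitely many $n$ there is an arc-transitive digraph on $n$ vertices whose random walk has $\beta=1$, $\Delta\ge\gamma\ge1/2$ and $\phi\le\sqrt{3/\log_2n}$.*

Section 2 collects the tools. Section 3 proves Theorem 1.1 from Theorem 1.3, and proves Theorem 1.2. Sections 4 and 5 prove Theorem 1.3, and Section 6 gives the construction.

## 2 Preliminaries – Lengths on Groups and Quoted Results

We write $J$ for the matrix with all entries $1/n$, and $\|\cdot\|$ for the Euclidean and operator norms. A doubly stochastic matrix has norm 1. All groups are finite, and all implied constants are absolute.

**Definition 2.1.** (Admissible length) A *length* on $G$ is a function $\ell:G\to[0,\infty)$ with $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$. It is *admissible* if every conjugacy class contains an element of length at most 1. For $Y\subseteq G$, write $\ell(Y)=\max_{y\in Y}\ell(y)$.

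A quotient $G/N$ carries the length $\min_{x\in gN}\ell(x)$. The notation $\ell(M/N)$ refers to this length. Admissibility passes to quotients, and to pullbacks along surjections.

**Lemma 2.2.** (Basic properties) *Let $\ell$ be admissible on $G$.*

1. *The symmetric set $\Sigma=\{g:\ell(g)\le1\}$ generates $G$.*
2. *Let $G$ act transitively on $\Omega$, and let $\emptyset\ne Z\subseteq\Omega$. Each point is moved into $Z$ by an element of length at most $|\Omega\setminus Z|$.*
3. *For a normal series $G=N_0\ge\dots\ge N_s=1$, we have $\ell(G)\le\sum_i\ell(N_{i-1}/N_i)$.*
4. *For $V\trianglelefteq G$, we have $\ell(V)\le1+2\ell(G/C_G(V))$.*
5. *Let $V$ be an abelian minimal normal subgroup, let $1\ne V_0\le V$, and put $k=\log_2[V:V_0]$. Then $\ell(V)\le(k+1)(2k+\ell(V_0))$.*

*Proof.* Part (1) is Jordan's theorem for the action on the cosets of $\langle\Sigma\rangle$. For (2), take a shortest path to $Z$ in the Schreier graph of $\Sigma$. For (3), note that an element of $N_{i-1}$ is the product of an element of length at most $\ell(N_{i-1}/N_i)$ and an element of $N_i$.

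For (4), let $v\in V$ and choose $g$ with $\ell(gvg^{-1})\le1$. We may replace $g$ by a shortest element of $gC_G(V)$.

Part (5) is a lemma of Milnor's type; compare [EMST26, Section 3]. Let $V_j$ be generated by the conjugates of $V_0$ by elements of $\Sigma^j$. If $V_j=V_{j+1}$, then $V_j$ is normal and so equals $V$. Hence $V_j=V$ for some $j\le k$. Discarding redundant conjugates, we write $V$ as a product of at most $k+1$ of them. ∎

We use the following published results. Here $T$ is a nonabelian simple group.

- **(R1)** If $T$ is of Lie type and bounded rank, every generating set gives diameter $(\log|T|)^{O(1)}$ [BGT11, PS16].
- **(R2)** For $N\ge12$, a generating set of $\mathrm{SL}_N(q)$, $\mathrm{SU}_N(q)$ or $\mathrm{Sp}_N(q)$ that contains a transvection gives diameter $(N\log q)^{O(1)}$ [Ebe23, Theorem 1.2], building on [GHS22].
- **(R3)** Every element of $T$ is a product of $O(\log|T|)$ elements of any given nontrivial conjugacy class [LS01].
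- **(R4)** We have $|\operatorname{Out}T|=O(\log|T|)$. If $T$ is not alternating and has a proper subgroup of index at most $n$, then $\log|T|=O(\log^2n)$ [KL90, Chapter 5].
- **(R5)** If a solvable group $K\le\mathrm{GL}_m(p)$ has order divisible by the prime $p$ and has no nontrivial normal $p$-subgroup, then $m\ge p-1$ [HH56, Theorem B].
- **(R6)** Let $N\ge10$ and $1\le r\le N/2$. A subgroup of $\operatorname{Alt}(N)$ of index less than both $\binom Nr$ and $\frac12\binom N{\lfloor N/2\rfloor}$ contains the pointwise stabilizer of a set of fewer than $r$ points [DM96, Theorem 5.2A].
- **(R7)** A proper subgroup of $\mathrm{PSL}_2(q)$ fixes a point of the projective line, or normalizes a split or nonsplit torus, or is one of $\operatorname{Alt}(4),\operatorname{Sym}(4),\operatorname{Alt}(5)$, or embeds in $\mathrm{PGL}_2(q_0)$ for a proper subfield $\mathbb F_{q_0}$ (Dickson; see [Hup67, II.8.27]).

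## 3 Lower Bound on $\phi$ and Upper Bound on $\tau$

We first outline the argument. Slow mixing produces an invariant pseudometric in which the space is large but the walk moves slowly. A gap in the eigenvalues forces the walk, for every symmetry $g$, to travel quickly from some $x$ to $gx$. So every $g$ moves some point only a little, and this contradicts Theorem 1.3.

In this section $A$ is transitive under $G$, and $Z_0,Z_1,\dots$ is the chain. In the lemmas we assume $\gamma>0$ and put
$$t_0=\lceil\ln(2n)/\gamma\rceil\le L/\gamma.$$
All pseudometrics are $G$-invariant, so the law of $d(Z_0,Z_j)$ does not depend on $Z_0$.

**Lemma 3.1.** (Twisted trace) *For every $g\in G$,*
$$\sum_xA^{t_0}(x,gx)\ge\tfrac12 .$$
*Consequently, if $\Pr[d(Z_0,Z_{t_0})>R]<1/(2n)$, then $\operatorname{diam}(d)\le L^{C_0}R$.*

*Proof.* The sum equals $\operatorname{Tr}(A^{t_0}P)$, where $P$ is the permutation matrix of $g$. The matrices $A$ and $P$ commute, fix $\mathbf 1$, and preserve $\mathbf 1^\perp$. Triangularizing them together on $\mathbf 1^\perp$ gives
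$$|\operatorname{Tr}(A^{t_0}P)-1|\le(n-1)(1-\gamma)^{t_0}\le\tfrac12 .$$
Thus some $x$ has $A^{t_0}(x,gx)\ge1/(2n)$. Under the hypothesis this forces $d(x,gx)\le R$, and Theorem 1.3 applies. ∎

The next lemma is the only place where $\beta$ enters. Its proof is the classical argument of Ottaviani and Hoffmann-Jørgensen.

**Lemma 3.2.** (Slow motion forces small diameter) *Let $\eta>0$. If $\mathbb E\,d(Z_0,Z_j)^2\le\eta j$ for all $j$, then*
$$\operatorname{diam}(d)^2\le17L^{2C_0+2}\,\eta\,(t_0+1/\beta).$$

*Proof.* The function $d$ is constant on each orbit of arcs. The case $j=1$ therefore shows that every step has length at most $b=\sqrt{\eta/\beta}$.

Put $r=2\sqrt{\eta t_0}$. Then $\Pr[d(Z_0,Z_j)>r]\le1/4$ for all $j\le t_0$. Let $\sigma$ be the first time that $d(Z_0,Z_\sigma)>2r$. Given $\sigma\le t_0$, with probability at least $3/4$ we have $d(Z_\sigma,Z_{t_0})\le r$, and then $d(Z_0,Z_{t_0})>r$. Hence $\Pr[\sigma\le t_0]\le1/3$.

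Restart the chain at $\sigma$ and repeat. Each completed stage moves the walk by at most $2r+b$, so
$$\Pr[d(Z_0,Z_{t_0})>k(2r+b)]\le3^{-k}.$$
Take $k=\lceil\log_2(2n)\rceil\le L$ and apply Lemma 3.1. Finally, $(2r+b)^2\le17\eta(t_0+1/\beta)$ by Cauchy–Schwarz. ∎

We now produce the pseudometric. The first step is a discrete form of the Gearhart–Prüss argument.

**Lemma 3.3.** (Approximate eigenvector) *Let $\|M\|\le1$ and $\|M^m\|>1/2$, where $m\ge2$ is even. Then there are $f\ne0$ and $\zeta\in\mathbb C$ with $|\zeta|=1$ and $\|Mf-\zeta f\|\le(7/m)\|f\|$.*

*Proof.* Choose a unit vector $f_0$ such that the vectors $f_j=M^jf_0$ satisfy $1/2\le\|f_j\|\le1$ for $0\le j\le m$. Put $w_j=\min\{j,m-j\}$ and $f=\sum_{j=0}^mw_j\zeta^{-j}f_j$. Then
$$Mf-\zeta f=\zeta\sum_{j=1}^m(w_{j-1}-w_j)\zeta^{-j}f_j .$$
For $\zeta$ uniform on the unit circle,
$$\mathbb E\|Mf-\zeta f\|^2\le m,\qquad \mathbb E\|f\|^2\ge\tfrac14\sum_jw_j^2\ge m^3/48.$$
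So some $\zeta$ has $\|Mf-\zeta f\|^2<49m^{-2}\|f\|^2$. ∎

**Lemma 3.4.** (Slow mixing gives a pseudometric) *Let $m\ge1/\gamma$ be even, and suppose $\|A^m-J\|>1/2$. Then some invariant pseudometric $d$ satisfies*
$$\operatorname{diam}(d)^2\ge\tfrac12,\qquad \mathbb E\,d(Z_0,Z_j)^2\le14j/m\quad\text{for all }j.$$

*Proof.* Let $Y\subseteq\mathbb C^X$ be the orthogonal complement of the span of the common eigenvectors of $G$. By transitivity, each one-dimensional character of $G$ occurs at most once in $\mathbb C^X$. So $Y^\perp$ has an orthogonal basis of common eigenvectors of $G$, and each of them is an eigenvector of $A$ and of its transpose. In particular $A$ preserves $Y$ and $Y^\perp$.

On $Y^\perp$, the norm of $A^m-J$ is at most $(1-\gamma)^m<1/2$. Hence $\|A^m|_Y\|>1/2$. Lemma 3.3 gives $f\in Y$ and $\zeta$ with $\|A^jf-\zeta^jf\|\le(7j/m)\|f\|$ for all $j$. Normalize $f$ so that $\frac1n\sum_x|f(x)|^2=1$.

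With $g$ uniform in $G$, put
$$K(x,y)=\mathbb E_g\,f(gx)\overline{f(gy)},\qquad d(x,y)=\sqrt{2-2|K(x,y)|}.$$
The functions $g\mapsto f(gx)$ are unit vectors in $L^2(G)$, and $d$ is their distance up to a phase. So $d$ is a pseudometric, and it is invariant. Moreover,
$$\sum_yA^j(x,y)K(y,x)=\frac1n\sum_z\overline{f(z)}\,(A^jf)(z),$$
and the right side has modulus at least $1-7j/m$. This gives the bound on $\mathbb E\,d(Z_0,Z_j)^2$.

The matrix $K$ is positive semidefinite, has trace $n$, commutes with $G$, and has range in $Y$. Its eigenspaces for nonzero eigenvalues are $G$-invariant subspaces of $Y$, so they have dimension at least 2. Every eigenvalue is therefore at most $n/2$, and $\sum_{x,y}|K(x,y)|^2\le n^2/2$. Some pair thus has $d(x,y)^2\ge2-\sqrt2>1/2$. ∎

The last lemma is standard. Both of its statements follow from results in [Meh22].

**Lemma 3.5.** *If $\|A^m-J\|\le1/2$, then $\phi\ge1/(4m)$ and $\tau_\epsilon\le m\lceil\log_2(\sqrt n/\epsilon)\rceil$.*

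*Proof.* For $|S|\le n/2$ we have
$$\langle\mathbf 1_S,A^m\mathbf 1_S\rangle\le|S|^2/n+\tfrac12|S|(1-|S|/n)\le\tfrac34|S|.$$
So the stationary chain has $Z_0\in S$ and $Z_m\notin S$ with probability at least $|S|/(4n)$. This probability is at most $m$ times the corresponding probability for one step. The second bound follows from $\|A^{km}-J\|\le2^{-k}$ and Cauchy–Schwarz. ∎

*Proof of Theorem 1.1.* Lemmas 3.2 and 3.4 show that $\|A^m-J\|\le1/2$ for every even
$$m>476L^{2C_0+3}(1/\gamma+1/\beta).$$
Lemma 3.5 then gives the upper bound in (2). The lower bound holds because every eigenvalue $\lambda\neq1$ satisfies $|\lambda|^{\tau_\epsilon}\le\epsilon$.

For (1), consider the lazy chain $A'=(I+A)/2$. For $|\lambda|\le1$ we have $|(1+\lambda)/2|^2\le(1+\operatorname{Re}\lambda)/2$, so $\gamma(A')\ge\Delta/4$. Also $\beta(A')=\beta/2$ and $\phi(A')=\phi/2$. The lower bound follows by applying the previous paragraph and Lemma 3.5 to $A'$. The upper bound is Fiedler's [Fie95].

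For (3), let $d$ be the distance in the underlying undirected graph, and let $D$ be its diameter. Apply Lemma 3.1 to $A'$, with $R$ equal to the time $t_0$ of $A'$. This gives $D=O(L^{C_0+1}/\Delta)$.

The rest is the local expansion argument of Aldous and Babai [Bab91]. For $|S|\le n/2$, let $d_S(x,y)$ be the probability that exactly one of $gx,gy$ lies in $S$, with $g$ uniform in $G$. This is a pseudometric whose average over all pairs is at least $|S|/n$. So some arc $(x,y)$ has $d_S(x,y)\ge|S|/(nD)$. Since $gx$ and $gy$ are both uniform,
$$\Pr[gx\in S,\ gy\notin S]=\tfrac12d_S(x,y)\ge\frac{|S|}{2nD}.$$
Hence $S$ has at least $|S|/(2D)$ out-neighbours outside $S$. The same holds for in-neighbours. Out-balls and in-balls of radius $O(DL)$ therefore contain more than half the vertices, which bounds the directed diameter. ∎

*Proof of Theorem 1.2.* Here $X=G=\operatorname{Sym}(N)$ and $Z_0=1$. Suppose that $\gamma>0$, that $m\ge1/\gamma$ is even, and that $\|A^m-J\|>1/2$. Take $d$ from Lemma 3.4 and put $\ell(g)=d(1,g)$.

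The first statement of Lemma 3.1 says that $Z_{t_0}$ lies in any given conjugacy class with probability at least half the density of that class. So every class of density at least $1/(2N)$ contains an element of length at most $R$, where $R^2=56Nt_0/m$. This applies to the cycle types $(N)$ and $(N-1,1)$, and to $(N-2,2)$ for odd $N$ or $(N-3,2,1)$ for even $N$.

The first two elements generate a 2-transitive group. A power of the third is a transposition of length at most $NR$. Conjugating it by words of length at most $N^2/2$ in the first two, we find that all transpositions have length at most $2N^2R$. So $\operatorname{diam}(d)\le2N^3R$, which gives $m\le448N^7t_0=O(N^8\gamma^{-1}\log N)$. Now apply Lemma 3.5, using the lazy chain for $\phi$. ∎

## 4 Generalization of Jordan's Theorem

We restate Theorem 1.3 in terms of lengths.

**Theorem 4.1.** *Let $\ell$ be an admissible length on $G$ that vanishes on a subgroup $H$ of index at most $n$. Then $\ell(G)\le L^{C_0}$.*

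To deduce Theorem 1.3, we may assume $R>0$. Fix a point $o$, let $H$ be its stabilizer, and put $\ell(g)=d(o,go)/R$. This length is admissible because $d(ho,gho)=R\,\ell(h^{-1}gh)$.

We bound the chief factors one at a time and add the results. We first obtain a bound in terms of $|G|$, and then pass to the index of $H$. The base case is proved in Section 5.

**Lemma 4.2.** (Simple groups) *Every admissible length on a nonabelian simple group $T$ satisfies $\ell(T)\le(\log_2|T|)^{O(1)}$.*

Abelian chief factors of large exponent are handled through Lemma 2.2(4). The following lemma shows that this recursion stops after two steps.

**Lemma 4.3.** (Large primes in linear groups) *Let $K\le\mathrm{GL}_m(p)$ be irreducible, with $p$ prime. Let $\Lambda$ be at least $m+2$, at least $\log_2|K|$, and at least $|\operatorname{Out}T|$ for every nonabelian composition factor $T$ of $K$. If $W$ is an abelian chief factor of $K$ of exponent $r>\Lambda$, then $|K/C_K(W)|$ divides $m!$.*

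*Proof.* Suppose first that $r\ne p$. Write $W=M/N$, and let $P$ be a Sylow $r$-subgroup of $M$. Then $PN=M$, and $K=M\,N_K(P)$ by the Frattini argument. Both $M$ and $C_K(P)$ centralize $W$. So $K/C_K(W)$ is a quotient of $N_K(P)/C_K(P)$.

Over $\overline{\mathbb F}_p$, the representations of $P$ are completely reducible, and the irreducible ones have degree a power of $r$. Since $r>m$, the group $P$ is diagonalizable. Its normalizer permutes its at most $m$ weight spaces, with kernel $C_K(P)$. This proves the claim.

We now show that $r=p$ is impossible. Suppose $p>\Lambda$. Let $F$ be the Fitting subgroup of $K$, let $E$ be the product of its components, and let $F^*=FE$. Recall that $[F,E]=1$ and $C_K(F^*)\le F^*$. By irreducibility, $p$ does not divide $|F|$.

Let $x\ne1$ be a $p$-element of $K$. It has order $p$, since $p>m$. If $x$ did not centralize $F$, then $F\langle x\rangle$ would contradict (R5). So $x$ centralizes $F$.

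Since $p>\Lambda$, the element $x$ normalizes each simple factor of $E/Z(E)$ and induces an inner automorphism on it. So for some $e\in E$, the element $e^{-1}x$ centralizes $E/Z(E)$, and hence the perfect group $E$. It also centralizes $F$, so $x\in F^*$.

Thus $p$ divides neither $|K/F^*|$ nor $|F|$. The group $F^*/F$ is a product of nonabelian simple groups. So $K$ has no composition factor of order $p$. ∎

**Lemma 4.4.** (Bound in terms of the order) *Every admissible length on $G$ satisfies $\ell(G)\le(2+\log_2|G|)^{O(1)}$.*

*Proof.* By (R4), there is $\Lambda=O(2+\log|G|)$ that is at least $2+\log_2|G|$ and at least $|\operatorname{Out}T|$ for every nonabelian composition factor $T$. When treating a chief factor $V$, we pass to the quotient in which $V$ is minimal normal, and we still call that quotient $G$.

Suppose $V=T_1\times\dots\times T_k$ is nonabelian. The subgroup $K=T_1C_G(T_1)$ has index at most $k|\operatorname{Out}T_1|\le\Lambda^2$. Given $x\in T_1$, choose $g$ with $\ell(gxg^{-1})\le1$. By Lemma 2.2(2), we can write $g=wc$ with $c\in K$ and $\ell(w)\le\Lambda^2$. Then $cxc^{-1}$ is a $T_1$-conjugate of $x$ of length at most $1+2\Lambda^2$. So $\ell/(1+2\Lambda^2)$ is admissible on $T_1$, and likewise on every $T_i$. Lemma 4.2 gives $\ell(V)\le\Lambda^{O(1)}$.

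Suppose $V$ is abelian of exponent $p\le\Lambda$. It contains some $v\ne1$ with $\ell(v)\le1$. Lemma 2.2(5) with $V_0=\langle v\rangle$ gives $\ell(V)\le3\Lambda^2$.

Let $b=\Lambda^{O(1)}$, with $b\ge1$, bound the length of all chief factors of these two kinds. We apply Lemma 2.2(3) three times.

- A quotient of $G$ whose order has no prime factor above $\Lambda$ has length at most $\Lambda b$.
- Let $K=G/C_G(V)$, where $V$ is any abelian chief factor. By Lemmas 4.3 and 2.2(4), every chief factor of $K$ has length at most $1+2\Lambda b$. So $\ell(K)\le3\Lambda^2b$.
- By Lemma 2.2(4), every chief factor of $G$ now has length at most $1+6\Lambda^2b$. So $\ell(G)\le7\Lambda^3b$. ∎

A transitive group can have order exponential in $n$, so Lemma 4.4 does not yet suffice. We need one counting lemma.

**Lemma 4.5.** *Let $T$ be a nonabelian simple group, and let $K\le T^k$ have index at most $n$ and contain none of the $k$ factors. Then $k\le2\log_2n$.*

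*Proof.* Write $T_I$ for the product of the factors indexed by $I$. Choose $I$ minimal with $KT_I=T^k$. Adjoining the factors in $I$ one at a time gives a strictly increasing chain of subgroups, so $|I|\le\log_2n$.

Let $I'$ be the complement of $I$. The group $K\cap T_{I'}$ is normalized by $K$ and by $T_I$. It is therefore a product of factors, and so it is trivial. Thus $K$ embeds in $T_I$ and maps onto $T_{I'}$. This gives $|I'|\le|I|$. ∎

*Proof of Theorem 4.1.* Take a chief series $(N_i)$ of $G$. If $HN_{i-1}=HN_i$, then $\ell(N_{i-1}/N_i)=0$. At most $\log_2n$ other factors remain. After passing to quotients, it suffices to show $\ell(V)\le L^{O(1)}$ for a minimal normal subgroup $V\not\le H$. By Lemmas 2.2(4) and 4.4, this holds whenever
$$\log|G/C_G(V)|\le L^{O(1)}.\tag{4.1}$$

Suppose $V$ is abelian. If $V\cap H\ne1$, then Lemma 2.2(5) gives $\ell(V)\le2L^2$. Otherwise $|V|\le n$, so $|\operatorname{Aut}V|\le n^{\log_2n}$ and (4.1) holds.

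Suppose $V=T_1\times\dots\times T_k$ is nonabelian, with $T_i\cong T$. By Lemma 4.5, at most $2L$ of the factors are not contained in $H$. If some factor is contained in $H$, then Lemma 2.2(2) conjugates every factor into $H$ by an element of length at most $2L$. In that case $\ell(V)\le8L^2$.

Otherwise $k\le2L$, and each $H\cap T_i$ is a proper subgroup of index at most $n$. By (R4), we have $\log|T|=O(L^2)$ unless $T=\operatorname{Alt}(N)$ with $N>10L$. In the former case (4.1) holds, because $|\operatorname{Aut}V|=|\operatorname{Aut}T|^kk!$.

It remains to treat $T_i=\operatorname{Alt}(\Omega_i)$ with $|\Omega_i|=N>10L$. By (R6) with $r=\lceil L\rceil$, the group $H$ contains $\operatorname{Alt}(\Omega_i\setminus\Theta_i)$ for some set $\Theta_i$ with $|\Theta_i|\le L$. Since $\operatorname{Aut}T=\operatorname{Sym}(N)$, the group $G$ acts transitively on the disjoint union of the $\Omega_i$, compatibly with conjugation.

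Let $x\in\Theta_1$. By Lemma 2.2(2), some $w$ of length at most $2L^2$ moves $x$ into some $\Omega_i\setminus\Theta_i$. The group $w^{-1}\operatorname{Alt}(\Omega_i\setminus\Theta_i)w$ moves $x$ and fixes at most $L$ points of $\Omega_1$. So it contains a 3-cycle $(x\,a\,b)$ with $a,b\notin\Theta_1$. Conjugating by $H\cap T_1$, we see that all 3-cycles of this form have length at most $4L^2$.

Any 3-cycle in $T_1$ can be conjugated off $\Theta_1$ by at most three of these, so it has length at most $24L^2$. Any element of $T_1$ can be made to fix $\Theta_1$ pointwise by multiplying it by at most $L$ 3-cycles. Hence $\ell(T_1)\le24L^3$. The same holds for each factor, so $\ell(V)\le48L^4$. ∎

## 5 Admissible Lengths on Simple Groups

We prove Lemma 4.2, using the classification.

The sporadic groups are finite in number, and (R1) covers the groups of Lie type of bounded rank. In $\operatorname{Alt}(N)$ some 3-cycle has length at most 1. By Lemma 2.2(2), all 3-cycles then have length at most $1+2N^3$, and every element is a product of at most $N$ of them. For the linear, unitary and symplectic groups, pull $\ell$ back to $\mathrm{SL}$, $\mathrm{SU}$ or $\mathrm{Sp}$. The set $\Sigma$ generates and contains a transvection, so (R2) applies.

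The groups $\mathrm P\Omega$ are not covered by (R2), and they occupy the rest of the section.

### 5.1 Orthogonal groups – notation and reduction

Let $V$ have dimension $N\ge12$ over $\mathbb F_q$. Let $Q$ be a quadratic form on $V$ with nondegenerate polar form $B$. (Odd $N$ with even $q$ gives a symplectic group, which has been treated.) Pull $\ell$ back to $G=\Omega(V)$. Call an element *short* if its length is at most $(N\log_2q)^c$. The absolute constant $c$ will be increased a bounded number of times. We must show that all of $G$ is short.

We use a linear form of escape from subvarieties, an idea of Eskin, Mozes and Oh [EMO05].

**Lemma 5.1.** (Escape) *Let $f$ be a polynomial of degree at most $k$ in the matrix entries. If $f$ does not vanish on all of $G$, then $f(w)\ne0$ for some $w$ with $\ell(w)\le(N^2+1)^k$.*

*Proof.* The functions on $G$ given by such polynomials form a translation-invariant space of dimension at most $(N^2+1)^k$. Let $\mathcal F_j$ be the subspace of functions vanishing on $\Sigma^j$. If $\mathcal F_j=\mathcal F_{j+1}$, then $\mathcal F_j$ is invariant under translation by $\Sigma$, and so it is zero. The dimensions therefore decrease strictly until they reach zero. ∎

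We recall some standard facts [Tay92, Chapter 11]. For singular $u\ne0$ and $z\perp u$, the Siegel transformation
$$\rho_{u,z}(x)=x+B(x,z)u-B(x,u)z-Q(z)B(x,u)u$$
lies in $G$. It satisfies $\rho_{u,z}\rho_{u,z'}=\rho_{u,z+z'}$ and $g\rho_{u,z}g^{-1}=\rho_{gu,gz}$.

A *line* is a totally singular 2-dimensional subspace. By Witt's theorem, $G$ is transitive on ordered bases of lines. For a line $U=\langle u_1,u_2\rangle$, the root subgroup $R_U=\{\rho_{u_1,au_2}:a\in\mathbb F_q\}$ depends only on $U$. Also $\rho_{u_2,u_1}=\rho_{u_1,u_2}^{-1}$.

Fix $U=\langle u_1,u_2\rangle$. A line $U'$ is *opposite* to $U$ if $B$ pairs the two perfectly. It then has a unique basis $x_1,x_2$ with $B(x_i,u_j)=\delta_{ij}$. Reducing this basis modulo $U$ gives a point $[U']$ of the affine space
$$\mathcal A=\{(x_1,x_2)\in(V/U)^2:\ B(x_i,u_j)=\delta_{ij}\},$$
whose group of translations is $(U^\perp/U)^2$.

Adding $\sum_jc_{ij}u_j$ to $x_i$ changes $Q(x_1)$, $Q(x_2)$ and $B(x_1,x_2)$ by $c_{11}$, $c_{22}$ and $c_{12}+c_{21}$. So every point of $\mathcal A$ comes from exactly $q$ opposite lines, and these form one $R_U$-orbit. An element $g$ that acts on $U$ as a scalar $a$ acts on $\mathcal A$ by $(x_1,x_2)\mapsto(agx_1,agx_2)$.

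**Lemma 5.2.** *Suppose that for some line $U$ the group $R_U$ is short, and every translation of $\mathcal A$ is induced by a short element fixing $U$ pointwise. Then $G$ is short.*

*Proof.* Being opposite to $U$ is the nonvanishing of a $2\times2$ determinant. By Lemma 5.1, every line, including $U$ itself, is moved to a line opposite to $U$ by a short element. By hypothesis, any two lines opposite to $U$ differ by a short element. So every line is the image of $U$ under a short element, and all root subgroups $R_{U'}$ are short. They contain a noncentral conjugacy class, and (R3) finishes the proof. ∎

We verify the hypothesis of Lemma 5.2 separately for small and large fields.

### 5.2 The case $q\le11$

Choose $U=\langle u_1,u_2\rangle$ with $\ell(\rho_{u_1,u_2})\le1$. Let $w$ have length at most $(N^2+1)^{50}$, and suppose that $y=wu_1$ and $y'=wu_2$ satisfy
$$B(y,u_1)=B(y,u_2)=B(y',u_1)=0,\qquad B(y',u_2)=1.\tag{5.1}$$
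The short element $\rho_{y,y'}$ fixes $u_1$ and sends $u_2$ to $u_2+y$. Hence
$$\rho_{y,y'}\,\rho_{u_1,u_2}\,\rho_{y,y'}^{-1}\,\rho_{u_1,u_2}^{-1}=\rho_{u_1,y}$$
is short.

We claim that the vectors $y$ obtained in this way generate $U^\perp/U$ additively. If not, there is $z\in U^\perp$ such that $\psi=\operatorname{Tr}_{\mathbb F_q/\mathbb F_p}B(\cdot,z)$ vanishes on all of them but not on $U^\perp$. Singular vectors generate $U^\perp$ additively, so there is a singular $y\in U^\perp$ with $\psi(y)\ne0$.

The space $\langle u_1,u_2,y\rangle$ is totally singular of dimension 3. So there is a singular $y'\perp y$ satisfying (5.1), and some $w\in G$ sends $(u_1,u_2)$ to $(y,y')$. The four values in (5.1), together with $B(y,z)$, are linear functions of $w$. The indicator that all five take their present values is a polynomial of degree $5(q-1)\le50$. Lemma 5.1 now gives a contradiction, proving the claim.

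Each class in $U^\perp/U$ is thus a sum of $O(N)$ such vectors. So it has a representative $z$ with $\rho_{u_1,z}$ short. By symmetry, it has a representative $z'$ with $\rho_{u_2,z'}$ short. These elements fix $U$ pointwise and translate $\mathcal A$ by $(-z,0)$ and $(0,-z')$. Finally, for $z,z'\in U^\perp$,
$$\rho_{u_2,z'}\,\rho_{u_1,z}\,\rho_{u_2,z'}^{-1}\,\rho_{u_1,z}^{-1}=\rho_{u_1,B(z,z')u_2},$$
so $R_U$ is short. Lemma 5.2 applies.

### 5.3 The case $q\ge13$

We use the model $(M_2(\mathbb F_q),\det)$ for a 4-dimensional space of plus type. Its lines are the spaces $U_l=\{x:\operatorname{im}x\subseteq l\}$, for 1-dimensional $l\le\mathbb F_q^2$, and their transposes. The root subgroup of $U_l$ acts as left multiplication by the unipotent matrices fixing $l$. Indeed, both groups have order $q$, and only $q$ isometries of this space fix $U_l$ pointwise.

**A short root subgroup.** Let $\omega$ generate $\mathbb F_q^*$. By admissibility, there are a hyperbolic pair $(e,f)$ and an element $h$ of length at most 1 such that
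$$he=\omega^2e,\qquad hf=\omega^{-2}f,\qquad h=1\text{ on }\langle e,f\rangle^\perp.$$
For a basis $(u_1,u_2)$ of a line, put
$$\delta=B(u_1,e)B(u_2,f)-B(u_2,e)B(u_1,f).$$
Every value of $\delta$ in $\mathbb F_q^*$ occurs. To see this, take a hyperbolic pair $(e',f')$ orthogonal to $(e,f)$, and let $u_1=f+e'$ and $u_2=\delta(e-f')$. Applying Lemma 5.1 to $\delta(1-\delta)$, we find a short $\rho=\rho_{u_1,u_2}$ with $\delta\ne0,1$. Put $U=\langle u_1,u_2\rangle$.

Since $\delta\ne0$, the space $W=\langle e,f\rangle+U$ is nondegenerate of dimension 4 and plus type, and $e,f\notin U$. Both $h$ and $\rho$ act trivially on $W^\perp$. Identify $W$ with $M_2(\mathbb F_q)$ so that $e=E_{11}$, $f=E_{22}$ and $U=U_l$, transposing if necessary. Then
$$h(x)=DxD,\qquad \rho(x)=\sigma x,$$
where $D=\operatorname{diag}(\omega,\omega^{-1})$ and $\sigma$ is a transvection fixing $l$.

The transvection $\sigma$ fixes neither coordinate axis, because $e,f\notin U$. It does not swap the axes, because $B(\rho e,f)=1-\delta\ne0$. The image of $D$ in $\mathrm{PSL}_2(q)$ has order $(q-1)/\gcd(2,q-1)$. This exceeds both 5 and $\sqrt q+1$, and it does not divide $q+1$. By (R7), $\sigma$ and $D$ generate $\mathrm{PSL}_2(q)$.

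By (R1), every element of $\mathrm{PSL}_2(q)$ is a word of length $(\log q)^{O(1)}$ in $\sigma$ and $D$. If such a word represents the matrix $s$, then the same word in $\rho$ and $h$ conjugates $\rho$ to left multiplication by $s\sigma s^{-1}$. Taking $s$ in the stabilizer of $l$, we see that all elements $\rho_{u_1,a^2u_2}$ are short. Every element of $\mathbb F_q$ is a sum of two squares, so $R_U$ is short.

**Short translations.** Let $U'=wU$ be opposite to $U$, with $\ell(w)\le(N^2+1)^4$. Then $R_{U'}$ is short. In the model for $U+U'$, the groups $R_U$ and $R_{U'}$ are opposite unipotent subgroups of $\mathrm{SL}_2(q)$. So for each $a\in\mathbb F_q^*$, a product of four of their elements acts as $a$ on $U$, as $a^{-1}$ on $U'$, and trivially on $(U+U')^\perp$. This short element acts on $\mathcal A$ as the dilation with centre $[U']$ and ratio $a$.

Take two such lines $U'$ and $U''$. The dilation with centre $[U'']$ and ratio $a^{-1}$, followed by the dilation with centre $[U']$ and ratio $a$, is the translation by $(1-a)([U']-[U''])$. The element inducing it fixes $U$ pointwise. Composing at most two such translations gives every scalar multiple of $[U']-[U'']$.

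It remains to show that these points $[U']$ affinely span $\mathcal A$. Suppose that an affine function $\psi\not\equiv0$ vanishes on all of them. Let $P(w)=(B(wu_i,u_j))_{i,j}$. By Cramer's rule, $\det P(w)^2\,\psi([wU])$ extends to a polynomial of degree at most 4 in $w$ that vanishes when $\det P(w)=0$. It is nonzero somewhere on $G$, because every point of $\mathcal A$ has the form $[wU]$. This contradicts Lemma 5.1.

Every translation is therefore a sum of at most $2N$ multiples of such differences, and Lemma 5.2 applies. This completes the proof of Lemma 4.2, and with it the proofs of Theorems 1.3 and 1.1. ∎

## 6 Construction of Non-expanding Arc-transitive Chains

A de Bruijn digraph fails to be transitive because words with repeated letters differ from the others. We remove those words, and we make the alphabet large enough that the eigenvalues stay small. The resulting digraphs are known [BFF97].

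**Construction 6.1.** Let $r\ge2$ and $N=2^{r+1}r^2$. The states are the words $x_1\cdots x_r$ of distinct letters from $\{1,\dots,N\}$. The chain moves from $x_1\cdots x_r$ to $x_2\cdots x_ry$, where $y$ is uniform among the letters other than $x_1,\dots,x_r$.

*Proof of Theorem 1.4.* Arcs correspond to words of $r+1$ distinct letters. So $\operatorname{Sym}(N)$ is transitive on arcs, and $\beta=1$.

If the word $y$ shares no letter with $x$, then $A^r(x,y)=(N-r)^{-r}\ge1/n$. The remaining words form at most a fraction $r^2/N$ of all words. Hence
$$\sum_y\big|A^r(x,y)-\tfrac1n\big|\le\frac{2r^2}N=2^{-r}.$$
So the chain is irreducible, and every eigenvalue other than 1 has modulus at most $1/2$.

Let $S$ be the set of words containing the letter 1. Then $|S|/n=r/N\le1/2$. The walk leaves $S$ exactly when that letter is in the first position, so $\phi\le1/r$. Finally, $\log_2n\le r\log_2N\le3r^2$. ∎

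## Summary of Results and Questions

For arc-transitive digraphs, the loss in the nonreversible Cheeger–Buser inequality lies between constant multiples of $(\log n)^{1/2}$ and $(\log n)^C$. For vertex-transitive digraphs of polylogarithmic degree, the eigenvalues determine the mixing time up to a polylogarithmic factor. For every transitive chain, they bound the diameter and the vertex expansion up to such a factor.

The main remaining question concerns chains with very light orbits of arcs.

**Conjecture.** *Every irreducible transitive chain satisfies $\phi\ge\Delta/L^C$, with no dependence on $\beta$.*

Theorem 1.2 proves this for walks on symmetric groups. In general, light arcs could account for the visits of the walk to rare conjugacy classes, such as the transvections, on which Section 5 depends.

**Open Problem.** What is the best exponent in Theorem 1.1(1), and is any loss needed for Cayley digraphs of bounded degree? Can Theorem 1.3 be proved without the classification?
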